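\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,OT1]{fontenc}
\usepackage[colorlinks]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
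\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Totally real solvable points]{On totally real solvable points of genus one curves via Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a genus one curve over $\Q$ with a real point, whose Jacobian $E$ has non-integral $j$-invariant. We prove that $C$ has a point over a \emph{totally real} solvable number field, provided that each prime $p\geq5$ dividing its period is a good ordinary prime for $E$ with surjective mod $p$ representation and $C(\Q_p)\neq\emptyset$. In particular, for a density one set of primes $p$, every element of $\Sha(E/\Q)[p^\infty]$ splits over such a field, whatever the rank of $E$. Ring class extensions of CM fields cannot achieve this. Our points are Heegner points on Shimura curves over non-normal totally real extensions of degree $p$.
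\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be a modular elliptic curve over a totally real field $k$; the main case is $k=\Q$. We say that a prime $p\geq 5$ is \emph{suitable} for $E/k$ if $p$ splits completely in $k$, $E$ has good ordinary reduction above $p$, and $G_k\to\mathrm{Aut}_{\F_p}(E[p])$ is surjective. A finite extension is called \emph{solvable} if its Galois closure has solvable Galois group.

We prove the following three results for curves $E$ with non-integral $j$-invariant and of arbitrary rank.
\begin{enumerate}
\item[Thm.~\ref{thm:main}.] Torsors under $E$ acquire points over solvable extensions in which prescribed places, including all real places, split completely.
\item[Cor.~\ref{cor:sha}.] At a suitable prime $p$, the $p$-part of the Tate--Shafarevich group is killed by totally real solvable extensions.
\item[Thm.~\ref{thm:affine}.] The algebraic and analytic ranks of $E$ both grow by exactly one in infinitely many totally real extensions of degree $p$ with Galois group $\F_p\rtimes\F_p^\times$.
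\end{enumerate}

\subsection{Totally real solvable points}
\subsubsection{}
\c{C}iperiani and Wiles \cite{CW} proved that an everywhere locally soluble genus one curve over $\Q$ with semi-stable Jacobian has a solvable point. Kim \cite{Kim} deduces part of this theorem from Kolyvagin's conjecture, with more control on the ramification of the splitting field. Both proofs split the torsor over ring class fields of an imaginary quadratic field. In a different direction, a theorem of Moret-Bailly \cite{MB} gives a totally real point on any smooth geometrically connected variety over $\Q$ with a real point, but it gives no solvability.

One would like to have both properties at once. For example, in potential modularity arguments such as \cite{Tay}, total reality allows one to use Hilbert modular forms and solvability would allow one to descend them. Ring class extensions do not help here. If $L$ is a ring class field of a CM extension $K/F$, then complex conjugation acts on $\Gal(L/K)$ by inversion. So the maximal totally real subfield of $L$ has $2$-power degree over $F$, and it splits no non-zero class of odd order in $\rH^1(F,E)$.

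\subsubsection{}
Our main result is a solvable form of Moret-Bailly's existence theorem in genus one.

\begin{thm}\label{thm:main}
Let $E$ be a modular elliptic curve over a totally real field $k$, and let $C$ be a torsor under $E$ of period $n$. Let $S$ be a finite set of places of $k$ containing the real places. Assume that
\begin{enumerate}
\item $\ord_v j(E)<0$ for some finite place $v\notin S$;
\item every prime $p\geq5$ dividing $n$ is suitable for $E/k$, and the places above it lie in $S$;
\item $C(k_v)\neq\emptyset$ for every $v\in S$.
\end{enumerate}
Then $C$ has a point over a finite solvable extension $F/k$ in which every place of $S$ splits completely. In particular, $F$ is totally real. One can arrange that every prime factor of $[F:k]$ divides $n$.
\end{thm}
\begin{proof}
See \S\ref{subsec:proofs}.
\end{proof}

\subsection{The capitulation of Tate--Shafarevich groups}
\begin{cor}\label{cor:sha}
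Let $E$ be an elliptic curve over $\Q$ with $j(E)\notin\Z$, and let $p\geq5$ be a good ordinary prime with surjective mod $p$ representation. Then every element of $\Sha(E/\Q)[p^\infty]$ splits over a totally real solvable number field. More generally,
$$\varinjlim_F\Sha(E/F)[p^\infty]=0,$$
where $F$ runs over the totally real solvable number fields in which $p$ splits completely.
\end{cor}
\begin{proof}
For each such $F$, the curve $E/F$ is modular and $p$ is suitable (\S\ref{subsec:fields}). Apply Theorem \ref{thm:main} with $k=F$ and with $S$ the set of places above $p\infty$.
\end{proof}

By theorems of Serre \cite{Se72,Se81}, the corollary applies to a set of primes of density one. If $E$ is semi-stable, it applies to every good ordinary $p\geq11$ by \cite{Maz}.

We do not prove the finiteness of $\Sha(E/\Q)[p^\infty]$, and we do not assume it: the corollary covers divisible elements too, if there are any. Our method does not treat supersingular or bad primes $p\geq5$, or curves with integral $j$-invariant.

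\subsection{Points over totally real affine extensions}
The splitting fields are built from the following extensions.

\begin{thm}\label{thm:affine}
Let $E$ be a modular elliptic curve with non-integral $j$-invariant over a totally real field $k$, and let $p$ be suitable for $E/k$. There exist a totally real solvable extension $F/k$ and infinitely many totally real extensions $F'/F$ of degree $p$, whose Galois closures have group $\F_p\rtimes\F_p^\times$, such that
$$\operatorname{rk}E(F')-\operatorname{rk}E(F)=1=\ord_{s=1}\frac{L(E/F',s)}{L(E/F,s)}.$$
\end{thm}
\begin{proof}
See \S\ref{subsec:proofs}.
\end{proof}

The Galois closure of $F'/F$ is a totally real dihedral extension of degree $2p$ of one of its subfields. Points over such fields belong to the setting of Darmon's conjectural construction \cite{Dar} and its generalizations. We make no claim about a relation with Stark--Heegner points.

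\subsection{The idea of proof and the relations with other work}
Let $W$ be the irreducible representation of $\F_p\rtimes\F_p^\times$ of dimension $p-1$. A class $c\in\rH^1(F,E[p])$ becomes the Kummer class of a point over $F'$ as soon as it is the reduction of a rational point on a certain twist of $E$ by $W$. We construct that point in three steps.

First, we choose the ramification of $F'/F$ so that the Selmer group of the twist has rank one and its generator reduces to $c$. This follows Kolyvagin's use of auxiliary primes \cite{Kol} and the comparison of Selmer groups of twists due to Mazur--Rubin \cite{MR04,MR07,MR10}. We have to control $p-1$ eigenspaces at once, and for this we replace a Kolyvagin prime by a block of $(p-1)/2$ primes.

Second, if $\eta$ is the quadratic character of $\F_p^\times$, then $W\otimes\eta\simeq W$. Hence
\begin{equation}\label{eqn:induction}
\mathrm{Ind}_{F'}^F\mathbf 1=\mathbf 1\oplus W,\qquad \mathrm{Ind}_{F'}^F(\eta|_{G_{F'}})=\eta\oplus W.
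\end{equation}
If $L(E^\eta/F,1)\neq0$, then the elliptic curve $E^\eta/F'$ has Selmer rank one, however large the rank of $E/F$ is. We can therefore look for the point on a Shimura curve over $F'$. Quadratic twists are used in a similar spirit for genus characters in \cite{BD}. For the representation $W$ in Kummer extensions, which are not totally real, see \cite{CFKS,DT}.

Third, we show that the Heegner point is non-torsion. We combine Wan's divisibility in the main conjecture \cite{Wan} with Disegni's $p$-adic Gross--Zagier formula \cite{Dis}. This route goes back to Perrin-Riou \cite{PR}, and Wan's theorem is applied over a base of even degree as in \cite{BCS}. The route requires a non-zero $p$-adic height, which is not known in general. We force it by making a place of multiplicative reduction highly ramified, so that its local height has a larger denominator than any other term. The local computation is a form of those in \cite{MT,Nek}. The converse theorem over $\Q$ announced by OpenAI and explained in \cite{BT} also obstructs first order deformations of Selmer classes, there in a tame direction. We do not use it.

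\subsection{Working hypotheses}\label{subsec:hyp}
In \S\S\ref{sec:base}--\ref{sec:twists}, until \S\ref{subsec:proofs}, we assume the following.
\begin{itemize}
\item $E$ is a modular elliptic curve over a totally real field $F$, and $p$ is suitable for $E/F$.
\item $S$ is a finite set of places of $F$ containing those above $p\infty$.
\item $\ord_vj(E)<0$ for some finite place $v\notin S$.
\end{itemize}
The set of places above $S$ in an extension is again denoted by $S$. A finite extension is \emph{$S$-solvable} if it is solvable and $S$ splits completely in it. A character is \emph{trivial at} $v$ if it is trivial on a decomposition group at $v$. We write $v_p$ for the $p$-adic valuation and $\mathfrak d_F$ for the different of $F/\Q$.

\subsection{The organization of this article}
Section \ref{sec:review} collects the results that we quote. Section \ref{sec:converse} derives a converse theorem from them. We choose the base field in \S\ref{sec:base} and the auxiliary primes in \S\ref{sec:selmer}. In \S\ref{sec:twists} we construct the points and prove the main theorems.

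\section{Review on Selmer groups and Heegner points}\label{sec:review}

\subsection{Solvable extensions}\label{subsec:fields}
\begin{lem}[{\cite[Lem. 4.1.2]{CHT}}]\label{lem:CHT}
Let $F$ be a number field. Given finite Galois extensions $M_v/F_v$ for finitely many places $v$, there is a finite solvable Galois extension of $F$ whose completions above each such $v$ are isomorphic to $M_v$.
\end{lem}

Towers and composita of $S$-solvable extensions are $S$-solvable. The working hypotheses persist in such extensions. Indeed, modularity follows from solvable base change to the Galois closure and solvable descent \cite{Lan}, \cite[Lem. 1.4]{BLGHT}. The mod $p$ image still contains the perfect group $\mathrm{SL}_2(\F_p)$, and its determinant is surjective because $p$ splits completely.

\subsection{Root numbers and central values}
Let $A$ be an elliptic curve over a totally real field $F$, and let $A^\mu$ be its twist by a quadratic character $\mu$. The root number of the twist is
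$$w(A^\mu/F)=\prod_vw(A^\mu/F_v)\mu_v(-1).$$
The factor at $v$ is $1$ if $v$ is a finite place of good reduction for $A$, and is $-\mu_v(-1)$ if $v$ is real. If $A$ has split multiplicative reduction at $v$, it is $-1$ for $\mu_v=1$ and $+1$ otherwise. Suppose that $\mu$ is non-trivial at exactly $s$ real places and exactly $r$ bad places of $A$, and that these $r$ places are split multiplicative. Then
\begin{equation}\label{eqn:sign}
w(A^\mu/F)=(-1)^{r+s}w(A/F).
\end{equation}

\begin{thm}\label{thm:known}
Let $A$ be a modular elliptic curve over a totally real field $F$, with multiplicative reduction at a place $v_0$.
\begin{enumerate}
\item Suppose that the reduction at $v_0$ is split. Given local characters of order at most two at finitely many places different from $v_0$, there are infinitely many quadratic characters $\mu$ with these local components, unramified at $v_0$, such that $L(A^\mu/F,1)\neq0$.
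\item If $L(A/F,1)\neq0$, then $A(F)$ and $\Sha(A/F)$ are finite.
\item The corank of $\Sel(F,A[p^\infty])$ is even if and only if $w(A/F)=1$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), we may assume that $\mu$ is prescribed at all real places and all bad places other than $v_0$. One of the two unramified choices at $v_0$ then gives root number $+1$, and \cite[Thm. B]{FH} applies. Part (2) is contained in \cite[Thm. A]{Zh}. Part (3) is the $p$-parity theorem for curves with non-integral $j$-invariant over totally real fields \cite[Thm. 2.4]{DD}.
\end{proof}

\subsection{Selmer groups and first order deformations}
Let $A/F$ have good ordinary reduction above $p$. Let $U$ be the tensor product of $V_pA$ with a finite image representation of $G_F$ over $\Q_p$ which is trivial at the places above $p$. For $v\mid p$ there is an ordinary filtration $0\to U^+_v\to U\to U^-_v\to0$ with $U_v^-$ unramified and $\rH^0(F_v,U_v^-)=0$. For finite $v\nmid p$ all the groups $\rH^i(F_v,U)$ vanish.

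Put
$$\ell=p^{-1}\log_p\circ\chi_{\mathrm{cyc}}:G_F\to\Z_p .$$
Let $U[\eps]=U\otimes\Q_p[\eps]/(\eps^2)$, with the action twisted by $1+\eps\ell$. Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those where $U$ ramifies. Define
$$\Sel(F,U)=\ker\Big(\rH^1(G_{F,\Sigma},U)\to\bigoplus_{v\mid p}\rH^1(F_v,U_v^-)\Big),$$
and define $\Sel(F,U[\eps])$ in the same way. These groups do not depend on $\Sigma$. If $U=V_pB$ for an abelian variety $B$, then the preimage $\Sel(F,T_pB)$ of $\Sel(F,U)$ in $\rH^1(G_{F,\Sigma},T_pB)$ is the usual compact Selmer group. It contains $B(F)\otimes\Z_p$, with torsion-free quotient $T_p\Sha(B/F)$.

\begin{defn}
We say that $U$ is \emph{rigid of rank one} over $F$ if $\dim\Sel(F,U)=1$ and the map $\Sel(F,U[\eps])\to\Sel(F,U)$ is zero.
\end{defn}

\subsection{$p$-adic $L$-functions}
Let $A$ be a modular elliptic curve over a totally real field $F$, and let $p$ be suitable for $A/F$. Let $L_p(A)\in\Z_p[[X]]\otimes\overline{\Q}_p$ be the cyclotomic $p$-adic $L$-function \cite{Dab}. Its value at $X=0$ is a non-zero multiple of $L(A/F,1)$.

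Let $K/F$ be a CM extension, with character $\kappa$, in which the places above $p$ split. Let $K_\infty$ be the compositum of the cyclotomic $\Z_p$-extension and the anticyclotomic $\Z_p^{[F:\Q]}$-extension of $K$, and put $\Lambda=\Z_p[[\Gal(K_\infty/K)]]$. For a sufficiently large finite set $\Sigma$, let $\mathfrak X$ be the Pontryagin dual of the $\Sigma$-imprimitive ordinary Selmer group of $A$ over $K_\infty$. Let $\mathcal L\in\Lambda\otimes\overline{\Q}_p$ be the corresponding $p$-adic $L$-function.

\begin{thm}[Wan]\label{thm:wan}
Assume that $[F:\Q]$ is even, that $K/F$ ramifies at some finite place, and that every finite place which divides $2p\mathfrak d_F$ or is bad for $A$ splits in $K$. Then $\mathrm{char}_\Lambda(\mathfrak X)\subseteq(\mathcal L)$ in $\Lambda\otimes\overline{\Q}_p$.
\end{thm}
\begin{proof}
This is \cite[Thm. 3]{Wan} in the case where the inert part $\mathfrak n^-$ of the conductor is trivial.
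\end{proof}

By the interpolation formulas, the restriction of $\mathcal L$ to the cyclotomic line is $L_p(A)L_p(A^\kappa)$ up to a unit of $\overline{\Q}_p[[X]]$. The same holds for the Rankin--Selberg $p$-adic $L$-function of \cite{Dis}.

\begin{thm}[Disegni, Yuan--Zhang--Zhang]\label{thm:disegni}
Let $K/F$ be any CM extension in which the places above $p$ split, and assume $w(A/K)=-1$. If $L_p(A)L_p(A^\kappa)$ has a simple zero at $X=0$, then $A(K)$ contains a non-torsion Heegner point and $L'(A/K,1)\neq0$.
\end{thm}
\begin{proof}
The first assertion follows from \cite[Thm. B]{Dis}. The second then follows from \cite[Thm. 1.2]{YZZ}.
\end{proof}

\section{A converse theorem for rigid Selmer groups}\label{sec:converse}

\begin{prop}\label{prop:converse}
Let $A$, $F$, $p$ and $K$ satisfy the hypotheses of Theorem \ref{thm:wan}, and suppose that $A$ has a place of split multiplicative reduction. If $V_pA$ and $V_pA^\kappa$ are both rigid of rank one over $F$, then
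$$\operatorname{rk}A(F)=1=\ord_{s=1}L(A/F,s).$$
\end{prop}
\begin{proof}
Put $V=V_pA$. Since $\rH^0(K,V)$ and the groups $\rH^0(K_v,V_v^-)$ vanish, the sequence
$$0\to\Sel(K,V)\xrightarrow{\eps}\Sel(K,V[\eps])\to\Sel(K,V)$$
is exact. Each term is the sum of the corresponding groups for $A$ and $A^\kappa$ over $F$. Thus $\Sel(K,V)$ and $\Sel(K,V[\eps])$ both have dimension two.

Let $R=\Q_p[[X]]$, viewed as a $\Lambda$-algebra through the cyclotomic quotient, and let $\mathfrak X_R=\mathfrak X\otimes_\Lambda R$. By the usual control argument, these two Selmer groups have the same dimensions as $\mathfrak X_R/X$ and $\mathfrak X_R/X^2$. Indeed, there is no global error term because $A(K)[p]=0$. The error terms above $p$ are finite because the unit root of Frobenius is not $1$, and there are no conditions at the other places of $\Sigma$. Nakayama's lemma now gives $\mathfrak X_R\simeq(R/X)^2$.

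The Fitting ideal of $\mathfrak X$ is contained in its characteristic ideal, and it generates the Fitting ideal $(X^2)$ of $\mathfrak X_R$. Theorem \ref{thm:wan} therefore gives
$$\ord_{X=0}L_p(A)+\ord_{X=0}L_p(A^\kappa)\leq2.$$
Both $A$ and $A^\kappa$ have root number $-1$ by Theorem \ref{thm:known}(3), so both summands are positive. Hence $L_p(A)$ has a simple zero at $X=0$.

By Theorem \ref{thm:known}(1), there is a second CM extension $K_1/F$, with character $\kappa_1$, which is split above $p$, unramified at a multiplicative place of $A$, and satisfies $L(A^{\kappa_1}/F,1)\neq0$. Theorem \ref{thm:disegni} shows that $A(K_1)$ is infinite and that $L(A/F,s)$ has a simple zero at $s=1$. Since $A^{\kappa_1}(F)$ is finite by Theorem \ref{thm:known}(2), the group $A(F)$ is infinite. Its rank is at most $\dim\Sel(F,V)=1$.
\end{proof}

\section{The choice of the base field}\label{sec:base}
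For a finite place $v$ with $\ord_vj(E)<0$, we define the \emph{weight} of $v$ to be
$$\omega(v)=v_p(\ord_vj(E))-v_p(\ell(\Fr_v)).$$
Here $v\nmid p$, and $\ell(\Fr_v)=p^{-1}\log_p\mathbf Nv$ is non-zero. If $v'$ lies above $v$ with ramification index $e$ and residue degree $f$, then
\begin{equation}\label{eqn:weight}
\omega(v')=\omega(v)+v_p(e)-v_p(f).
\end{equation}
Let $\omega_0$ be the largest weight, and let $\cT$ be the set of places of weight $\omega_0$.

\begin{prop}\label{prop:base}
After replacing $F$ by an $S$-solvable extension, the degree $[F:\Q]$ is even and there exist a surjective character $\delta:G_F\to\F_p^\times$ and a totally odd quadratic character $\kappa$ with the following properties, where $\eta=\delta^{(p-1)/2}$.
\begin{enumerate}
\item[(F1)] We have $\omega_0\geq3$, and $E$ has split multiplicative reduction at every place of $\cT$.
\item[(F2)] The character $\delta$ is trivial at $S\cup\cT$. The character $\eta$ is non-trivial at exactly one bad place $\fq$ of $E$, and $E$ has split multiplicative reduction at $\fq$.
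\item[(F3)] The character $\kappa$ is trivial at every finite place which divides $2p\mathfrak d_F$, is bad for $E$, or is ramified for $\delta$. It is ramified at some finite place.
\item[(F4)] $L(E^\eta/F,1)\neq0$ and $L(E^{\eta\kappa}/F,1)\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
We rename the field $F$ after each extension.

\emph{Step 1.} At a place where $j(E)$ is not integral, $E$ is a quadratic twist of a Tate curve. So after quadratic extensions split at $S$, there are two places $\fq_0\neq\fq$ outside $S$ where $E$ has split multiplicative reduction.

Let $\varpi$ be a uniformizer at $\fq_0$, and let $n$ be large. By Lemma \ref{lem:CHT}, choose an $S$-solvable Galois extension $M/F$ which is split at all bad places other than $\fq_0$, and whose completion $M_u$ at a place $u\mid\fq_0$ is the Galois closure of $F_{\fq_0}(\varpi^{1/p^n})$. Replace $F$ by the fixed field of the subgroup $\Gal(M_u/F_{\fq_0}(\varpi^{1/p^n}))$ of $\Gal(M/F)$, and replace $\fq$ by a place above it. By \eqref{eqn:weight}, the place below $u$ has weight $\omega(\fq_0)+n$, while the weights away from $\fq_0$ are unchanged. For large $n$, the set $\cT$ therefore lies above $\fq_0$. Then (F1) holds, $\cT\cap S=\emptyset$, and $\fq\notin\cT$. All further extensions will be quadratic, so they preserve these facts.

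\emph{Step 2.} Make a quadratic extension which is split at $S$ and at all bad places except $\fq$, and is not split at $\fq$. Now $[F:\Q]$ is even, and $w(E/F)=-1$ by \eqref{eqn:sign}. Theorem \ref{thm:known}(1), with $v_0=\fq$, gives a quadratic character $\eta$ with $L(E^\eta/F,1)\neq0$ which is unramified at $\fq$ and trivial at $S$ and at all other bad places. By \eqref{eqn:sign}, it is non-trivial at $\fq$.

\emph{Step 3.} Let $2^t$ be the exact power of $2$ dividing $p-1$. We construct characters $\delta_j:G_F\to\F_p^\times$ for $1\leq j\leq t$, trivial at $S\cup\cT$, with $\delta_j^{2^{j-1}}=\eta$. We start from $\delta_1=\eta$.

Suppose that $\delta_j$ is given and $j<t$. The obstruction to extracting a square root of $\delta_j$ is a class $\beta\in\mathrm{Br}(F)[2]$, which vanishes at $S\cup\cT$. Apply Theorem \ref{thm:known}(1) to $E^\eta$ with $v_0\in\cT$. We obtain $\mu$ with $L(E^{\eta\mu}/F,1)\neq0$ which is trivial at $S$, ramified at $\fq$, and non-trivial wherever $\beta$ is locally non-zero. Replace $F$ by the quadratic extension cut out by $\mu$. We still have $L(E^\eta/F,1)\neq0$. There is a single place above $\fq$, and $\eta$ is still unramified and non-trivial there. The class $\beta$ has become zero, so $\delta_j$ has a square root. Its components at $S\cup\cT$ have order at most two, and we remove them by a global quadratic twist. This gives $\delta_{j+1}$.

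By the Grunwald--Wang theorem, there is a character of odd order $(p-1)/2^t$ which is trivial at $S\cup\cT$. Its product $\delta$ with $\delta_t$ is surjective and satisfies (F2).

\emph{Step 4.} Apply Theorem \ref{thm:known}(1) once more to $E^\eta$ with $v_0\in\cT$. There are infinitely many totally odd $\kappa$ with $L(E^{\eta\kappa}/F,1)\neq0$ which are trivial at the places listed in (F3), except possibly at $v_0$. Since $[F:\Q]$ is even and $w(E^\eta/F)=w(E^{\eta\kappa}/F)=1$, formula \eqref{eqn:sign} shows that they are trivial at $v_0$ as well. All but finitely many of them ramify at some finite place.
\end{proof}

We fix $F$, $\delta$ and $\kappa$ as in the proposition. From now on, $A$ denotes either of the curves $E$ and $E^\kappa$. By \eqref{eqn:sign},
\begin{equation}\label{eqn:signs}
w(A/F)=-1,\qquad w(A^\eta/F)=1.
\end{equation}

\section{Isolating a class in a mod $p$ Selmer group}\label{sec:selmer}

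\subsection{Auxiliary primes}
\subsubsection{}
Let $F_0$ be the field cut out by $\delta$, let $\Delta=\Gal(F_0/F)$, and put $m=(p-1)/2$. Let $\Sigma$ consist of $S$, the places listed in (F3), and the places where $\kappa$ ramifies. We have
\begin{equation}\label{eqn:Gamma}
\Gamma:=\Gal(F(E[p],\delta,\kappa)/F)=\mathrm{GL}_2(\F_p)\times\F_p^\times\times\{\pm1\}.
\end{equation}
Indeed, $\delta$ is totally even and $\kappa$ is totally odd. Moreover, $F(\delta,\kappa)$ is split above $p$, whereas the maximal abelian subextension $F(\mu_p)$ of $F(E[p])/F$ is totally ramified there.

For $i\in\Z/(p-1)$, put $M_i=A[p]\otimes\delta^i$. Restriction identifies $\rH^1(F,M_i)$ with the $\delta^{-i}$-eigenspace of $\rH^1(F_0,A[p])$, which we call \emph{component $i$}. We use the same language for semi-local cohomology. The Cartier dual of $M_i$ is $M_{-i}$.

\subsubsection{}
Fix a generator $d$ of $\F_p^\times$. For $1\leq a\leq m$, an \emph{auxiliary prime of type $a$} is a prime $\lambda\notin\Sigma$ of $F$ such that $\delta(\Fr_\lambda)=d$, $\kappa(\Fr_\lambda)=1$, and $\Fr_\lambda$ has the distinct eigenvalues $d^a,d^{1-a}$ on $E[p]$.

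Such a prime is inert in $F_0$, the module $A[p]$ is trivial over $F_{0,\lambda}$, and $\mathbf N\lambda\equiv d\pmod p$. Thus $\rH^1(F_\lambda,\F_p(\delta))\simeq F_\lambda^\times/F_\lambda^{\times p}$ is a line, spanned by a ramified class $\chi_\lambda$. We have
$$\rH^1(F_{0,\lambda},A[p])=\rH^1_{\mathrm{ur}}\oplus\rH^1_{\mathrm{tr}},\qquad \rH^1_{\mathrm{tr}}:=\chi_\lambda\otimes A[p].$$
Both summands are maximal isotropic for the local Tate pairing. As $\Delta$-modules they are $\delta^a\oplus\delta^{1-a}$ and $\delta^{a-1}\oplus\delta^{-a}$, respectively. So for each $j\in\{-a,a-1\}$ there is an unramified line in component $j$, and it is dual to a transverse line in component $-j$. The two values of $j$ have opposite parity, so the two sets $\{j,-j\}$ are disjoint.

For a finite set $\cQ$ of auxiliary primes, let
$$\cS^\cQ(A)=\bigoplus_i\cS_i^\cQ(A)\subseteq\rH^1(F_0,A[p])$$
be the Selmer group with the transverse condition at $\cQ$ and the Kummer condition elsewhere. We often omit $A$ and $\cQ$, and we write $s_i=\dim\cS_i$.

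\begin{lem}\label{lem:start}
If $\cQ=\emptyset$, then $s_i=s_{-i}$ for every $i$, $s_0$ is odd, and $s_m$ is even.
\end{lem}
\begin{proof}
The local conditions on $M_i$ and $M_{-i}$ are exact annihilators. By the Greenberg--Wiles formula, $s_i-s_{-i}$ is the sum over $v$ of the dimension of the local condition minus $\dim\rH^0(F_v,M_i)$. For finite $v$, this difference is the $\Z_p$-rank of an eigenspace of the $p$-adic completion of $A(F_0\otimes_FF_v)$. It is $1$ if $v\mid p$ and $0$ otherwise. For real $v$ it is $-1$. The sum is zero.

The groups $\cS_0$ and $\cS_m$ are the $p$-Selmer groups of $A$ and $A^\eta$ over $F$. Neither curve has an $F$-rational point of order $p$. So the parities follow from the Cassels--Tate pairing, Theorem \ref{thm:known}(3), and \eqref{eqn:signs}.
\end{proof}

\begin{lem}\label{lem:oneprime}
Adjoin to $\cQ$ a new auxiliary prime $\lambda$ of type $a$. Only the components $\pm j$ with $j\in\{-a,a-1\}$ can change, and they change as follows.
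\begin{enumerate}
\item If $\loc_\lambda\cS_j\neq0$, then $\cS_j$ is replaced by the hyperplane $\ker(\loc_\lambda)$. If $j\neq-j$, then $\cS_{-j}$ is unchanged.
\item If $\loc_\lambda\cS_j=0$, then $\cS_{-j}$ is replaced by $\cS_{-j}\oplus\F_py$ for a class $y$ ramified at $\lambda$. If $j\neq-j$, then $\cS_j$ is unchanged.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $j\neq-j$. Then $\rH^1(F_\lambda,M_j)$ and $\rH^1(F_\lambda,M_{-j})$ are dual lines. Adjoining $\lambda$ changes the local condition on $M_j$ from the whole line to zero, and that on $M_{-j}$ from zero to the whole line. The assertion is then Poitou--Tate duality \cite[Thm. 2.3.4]{MR04}.

If $j=-j$, then $\rH^1(F_\lambda,M_j)$ is a hyperbolic plane for the symmetric Tate pairing. Its only isotropic lines are the unramified line and the transverse line. By Poitou--Tate duality, the Selmer group with no condition at $\lambda$ has one of these lines as its image. It is the unramified line in case (1) and the transverse line in case (2).
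\end{proof}

\begin{lem}\label{lem:chebotarev}
Fix $a$. For each of the four pairs $\alpha=(A,j)$ with $j\in\{-a,a-1\}$, let $U_\alpha$ be a finite subgroup of $\rH^1(F,A[p]\otimes\delta^j)$, and let $U'_\alpha\subseteq U_\alpha$ have codimension at most one. There are infinitely many auxiliary primes $\lambda$ of type $a$ such that $\ker(\loc_\lambda|U_\alpha)=U'_\alpha$ for all four $\alpha$.
\end{lem}
\begin{proof}
Write $M_\alpha$ for the four modules, and put $N=F(E[p],\delta,\kappa)$. By \eqref{eqn:Gamma}, the $M_\alpha$ are absolutely irreducible and pairwise non-isomorphic. Also $\rH^1(\Gamma,M_\alpha)=0$, because a central element acts by $-1$. So restriction to $G_N$ is injective on each $U_\alpha$. It follows that the evaluation map
$$G_N\to\bigoplus_\alpha\mathrm{Hom}(U_\alpha,M_\alpha)$$
is surjective, since a proper $\Gamma$-submodule of the target is killed by evaluation at a non-zero element of some $U_\alpha$.

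Choose $g_0\in G_F$ with image $(\mathrm{diag}(d^a,d^{1-a}),d,1)$ in $\Gamma$. Each $M_\alpha/(g_0-1)M_\alpha$ is a line. For $h\in G_N$ and a cocycle $u$, we have $u(hg_0)=u(h)+u(g_0)$. Hence evaluation at $hg_0$ realizes any prescribed linear maps $U_\alpha\to M_\alpha/(g_0-1)M_\alpha$. These maps are the localizations at primes with Frobenius $hg_0$ in the finite extension of $N$ cut out by the $U_\alpha$. The Chebotarev density theorem completes the proof.
\end{proof}

\subsection{Blocks of auxiliary primes}\label{subsec:blocks}
Suppose that $s_i=s_{-i}$ for all $i$ and both $A$. To \emph{adjoin a block} to $\cQ$ means to adjoin auxiliary primes of types $1,2,\dots,m$, in this order, according to the following rule. At the prime of type $a$, for both $A$ and each non-zero $j\in\{-a,a-1\}$, we require the localization of the current group $\cS_j$ to be non-zero whenever that group is non-zero. Lemma \ref{lem:chebotarev} permits this. It also leaves us free to prescribe the kernel of localization in component $0$, which occurs only at the prime of type $1$.

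Let $1\leq i\leq m-1$. The components $\pm i$ are affected only by the prime of type $i$, with $j=-i$, and by the prime of type $i+1$, with $j=i$. If $s_i>0$, then the first prime lowers $s_{-i}$ and the second lowers $s_i$. If $s_i=0$, then the first prime raises $s_i$ to $1$ and the second lowers it again. Thus a block has the effect
\begin{equation}\label{eqn:block}
s_i\mapsto\max(s_i-1,0)\quad(i\neq0,m),\qquad s_m\mapsto|s_m-1|.
\end{equation}
In particular, the equalities $s_i=s_{-i}$ are preserved. In component $0$ we may, separately for each $A$, either replace $\cS_0$ by any chosen hyperplane or enlarge it by one dimension. By Lemma \ref{lem:start}, if $\cQ$ is built from $r$ blocks, then
\begin{equation}\label{eqn:parity}
s_0-1\equiv s_m\equiv r\pmod2.
\end{equation}

\subsection{Isolated classes}
For $v\in\cT$, we have $A(F_v)=F_v^\times/q_v^\Z$, and $\ord_vq_v=-\ord_vj(E)$ is divisible by $p$. So the valuation induces a surjection $b_v:A(F_v)/p\to\F_p$. For a class $c\in\rH^1(F,A[p])$ satisfying the Kummer condition at $\cT$, put
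\begin{equation}\label{eqn:Q}
b(c)=(b_v(c))_{v\in\cT}\in\F_p^{\cT},\qquad Q(c)=\sum_{v\in\cT}\frac{p^{\omega_0}\ell(\Fr_v)}{\ord_vq_v}\,b_v(c)^2\in\F_p.
\end{equation}
Each coefficient is a $p$-adic unit by the definition of $\cT$.

\begin{defn}
A class $c_E\in\rH^1(F,E[p])$ is \emph{isolated} by a non-empty set $\cQ$ if there is a class $c_{E^\kappa}\in\rH^1(F,E^\kappa[p])$ such that
$$\cS^\cQ(A)=\F_p\,c_A\quad\text{and}\quad Q(c_A)\neq0\qquad\text{for }A=E,E^\kappa.$$
\end{defn}

\begin{prop}\label{prop:isolate}
Every $c\in\Sel(F,E[p])$ is a linear combination of two isolated classes. Moreover, there are infinitely many sets $\cQ$ which isolate some class.
\end{prop}
\begin{proof}
We first enlarge the groups $\cS_0$ until $b:\cS_0(A)\to\F_p^\cT$ is surjective for both $A$. Suppose that it is not surjective for some $A$. Let $\cS_0^\sharp\supseteq\cS_0$ be obtained by replacing the condition at each $v\in\cT$ by the annihilator of $\ker b_v$. By Poitou--Tate duality, $\cS_0^\sharp/\cS_0$ is dual to the cokernel of $b$. So we can choose $y^\sharp\in\cS_0^\sharp\setminus\cS_0$.

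Adjoin a block whose first prime $\lambda$ satisfies $\loc_\lambda\cS_0=0$ for both curves and $\loc_\lambda y^\sharp\neq0$. Let $y$ be the new class in component $0$ for $A$. The reciprocity law gives
$$\sum_{v\in\cT}\langle y,y^\sharp\rangle_v=-\langle y,y^\sharp\rangle_\lambda\neq0.$$
The functional $\sum_{v\in\cT}\langle\,\cdot\,,y^\sharp\rangle_v$ factors through $b$, and it vanishes on the old group $\cS_0$, again by reciprocity. Hence the image of $b$ has grown. After finitely many blocks, $b$ is surjective for both curves, and $c$ still lies in $\cS_0(E)$.

Choose $c'\in\cS_0(E)$ and $c_{E^\kappa}\in\cS_0(E^\kappa)$ on which $Q$ is non-zero. The polynomial $Q(c+tc')$ has degree two in $t$, so it is non-zero for some $t\in\F_p$. It remains to isolate $c_E$, where $c_E$ is either $c'$ or $c+tc'$.

Continue to adjoin blocks. If $s_0(A)>1$, replace $\cS_0(A)$ by a hyperplane containing $c_A$. If $s_0(A)=1$, enlarge it. Then $c_A$ always survives, and $s_0-1$ follows the same rule as $s_m$ in \eqref{eqn:block}. After sufficiently many blocks, we have $s_i=0$ for $i\neq0,m$, while $s_0-1$ and $s_m$ lie in $\{0,1\}$. By \eqref{eqn:parity}, we get $\cS^\cQ(A)=\F_pc_A$ for both curves whenever the total number of blocks is large and even.
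\end{proof}

\section{Splitting torsors over totally real affine extensions}\label{sec:twists}
Until \S\ref{subsec:proofs}, we fix a class $c_E$ isolated by $\cQ$, together with its companion $c_{E^\kappa}$.

\subsection{The extension}
Call a prime outside $\Sigma\cup\cQ$ \emph{silent} if it splits completely in $F(\delta,\kappa,\mu_p)$ and its Frobenius acts on $E[p]$ by $-1$. The local cohomology of $A[p]$ vanishes at a silent prime.

\begin{lem}\label{lem:chi}
There exist a finite set $\cR$ of silent primes and a class $\chi\in\rH^1(G_{F,\Sigma\cup\cQ\cup\cR},\F_p(\delta))$ which is locally zero at $\Sigma$ and restricts to $\chi_\lambda$ at each $\lambda\in\cQ$.
\end{lem}
\begin{proof}
Let $y$ be a non-zero element of the finite group $\rH^1(G_{F,\Sigma\cup\cQ},\mu_p\otimes\delta^{-1})$. Since $F(\delta,\kappa,\mu_p)/F$ has degree prime to $p$, the class $y$ cuts out a cyclic extension of $F(\delta,\kappa,\mu_p)$ of degree $p$. This extension is linearly disjoint from the $\mathrm{SL}_2(\F_p)$-extension generated by $E[p]$. So $y$ is locally non-zero at some silent prime. Let $\cR$ contain one such prime for each $y$.

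No non-zero class in $\rH^1(G_{F,\Sigma\cup\cQ\cup\cR},\mu_p\otimes\delta^{-1})$ then vanishes locally at all of $\cR$. By Poitou--Tate duality, $\rH^1(G_{F,\Sigma\cup\cQ\cup\cR},\F_p(\delta))$ surjects onto the sum of the local cohomology groups at $\Sigma\cup\cQ$.
\end{proof}

Choose a cocycle representing $\chi$, and let $\sigma\in G_F$ act on the set $\F_p$ by $t\mapsto\delta(\sigma)t+\chi(\sigma)$. This action cuts out an extension $L/F$ with group $\F_p\rtimes\F_p^\times$. Let $F'$ be the fixed field of the stabilizer of $0$. The places of $F_0$ above $\Sigma$ split completely in $L$. By (F2), the places in $S\cup\cT$ split completely in $L/F$. Thus $F'/F$ is $S$-solvable of degree $p$.

Let $B=(\mathrm{Res}_{F'/F}A)/A$. Put $\cO=\Z_p[\zeta]$ and $\pi=\zeta-1$, where $\zeta$ is a primitive $p$-th root of unity. Let $G_F$ act $\Z_p$-linearly on $\cO$ by $\sigma(\zeta^t)=\zeta^{\delta(\sigma)t+\chi(\sigma)}$. Then
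$$\bT:=T_pB=T_pA\otimes\cO,\qquad\bV:=V_pB=V_pA\otimes W,\qquad\bT/\pi\bT=A[p].$$

\begin{lem}\label{lem:rankone}
The $\Z_p$-module $\Sel(F,\bT)$ is free of rank one, and it has a generator whose reduction modulo $\pi$ is $c_A$.
\end{lem}
\begin{proof}
We first show that its rank is odd. For $v\in\Sigma$, the decomposition group $D_v$ in $\Gal(L/F)$ is conjugate to a subgroup of $\F_p^\times$. Hence $F'\otimes_FF_v$ is the product of $F_v$ and $(p-1)/|D_v|$ copies of a completion of $F_0$. The number of copies is odd exactly when $\eta$ is non-trivial at $v$. Among the real and bad places of $E$, this happens only at the split multiplicative place $\fq$. Therefore $w(E/F')=-w(E/F)$. By \eqref{eqn:sign}, twisting by $\kappa$ changes neither of these signs. Theorem \ref{thm:known}(3) and \eqref{eqn:induction} show that $\dim\Sel(F,\bV)$ is odd.

Now put $\mathfrak S=\Sel(F_0,\bT)$. This is a non-zero finitely generated $\cO$-module, and it is free because $A(F_0)[p]=0$. It is saturated in the global cohomology group, so $\mathfrak S/\pi$ injects into $\rH^1(F_0,A[p])$. We claim that the image lies in $\cS^\cQ(A)$.

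Above $\Sigma$, the local Galois action on $\cO$ is trivial. There the local condition on $\bT$ is the Kummer condition for $T_pA$ tensored with $\cO$, and it reduces to the Kummer condition for $A[p]$. Outside $\Sigma\cup\cQ\cup\cR$ the classes are unramified, and above $\cR$ there is nothing to check.

Let $\lambda\in\cQ$. The group $\rH^1(F_{0,\lambda},\bT)$ is the image of $\rH^0(F_{0,\lambda},\bV/\bT)$. An element of inertia acts on $\bT$ by $\zeta$, so these invariants are represented by elements $e\otimes\pi^{-1}$ with $e\in T_pA$. The associated cocycle is
$$\sigma\mapsto\sigma e\otimes\frac{\zeta^{\chi(\sigma)}-1}{\pi}+(\sigma e-e)\otimes\pi^{-1}\equiv\chi(\sigma)e\pmod{\pi\bT},$$
because $\sigma e-e\in pT_pA$. Its reduction is transverse, which proves the claim.

It follows that $\mathfrak S$ has rank one over $\cO$ and that $\mathfrak S/\pi=\F_pc_A$. The group $\Delta\simeq\Gal(\Q_p(\zeta)/\Q_p)$ acts semi-linearly on $\mathfrak S$, so $\mathfrak S^\Delta=\Sel(F,\bT)$ has rank one over $\Z_p$. Since $|\Delta|$ is prime to $p$ and $c_A$ is fixed by $\Delta$, the module $\mathfrak S^\Delta$ surjects onto $\F_pc_A$.
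\end{proof}

\subsection{The rigidity of the generator}
The next proof computes the leading term of a cyclotomic $p$-adic height. We work directly with cochains, since the class is not yet known to come from a point.

\begin{prop}\label{prop:rigid}
The representation $\bV$ is rigid of rank one over $F$.
\end{prop}
\begin{proof}
The form $(\alpha,\beta)=\mathrm{Tr}_{\cO/\Z_p}(\alpha\bar\beta)$ on $\cO$ is symmetric and $G_F$-invariant, and
\begin{equation}\label{eqn:trace}
(\alpha,\alpha)\equiv-(\alpha\bmod\pi)^2\pmod p.
\end{equation}
Together with the Weil pairing, it gives an alternating pairing $\bT\times\bT\to\Z_p(1)$, which we use for cup products. The subspaces $\bV_v^+$ for $v\mid p$ are isotropic. For finite $v\nmid p$, put $\bV_v^+=0$. We write $\partial$ for the coboundary.

Let $x$ be a $\bT$-valued cocycle representing the generator in Lemma \ref{lem:rankone}. Suppose that its class lifts to $\Sel(F,\bV[\eps])$. We may write the lift as $x+\eps y$, where $y$ is a $\bV$-valued cochain with $\partial y=-\ell\cup x$.

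Work with the group $G_{F,\Sigma'}$, where $\Sigma'\supseteq\Sigma\cup\cQ\cup\cR$ is so large that the ring of $\Sigma'$-integers has trivial class group. Then $\rH^2(G_{F,\Sigma'},\Z_p(1))$ is torsion-free and is detected by its local invariants. Locally at each finite place, $x$ is cohomologous over $\Q_p$ to a cocycle with values in $\bV_v^+$. So the local invariants of $x\cup x$ vanish, and $x\cup x=\partial\gamma$ for a cochain $\gamma$ with values in $\Z_p(1)$. The cochain
$$z=y\cup x-\ell\cup\gamma$$
is a $2$-cocycle with values in $\Q_p(1)$. Hence
\begin{equation}\label{eqn:reciprocity}
\sum_v\inv_v(z)=0.
\end{equation}

At every finite $v$, we can write $x+\eps y$ as the sum of a cocycle $x^++\eps y^+$ with values in $\bV_v^+[\eps]$ and the coboundary of an element $u+\eps u'$. Explicitly,
$$x=x^++\partial u,\qquad y=y^++\ell\cup u+\partial u',\qquad\partial y^+=-\ell\cup x^+.$$
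Now $y^+\cup x^+=0$, and $y^+\cup\partial u=-\ell\cup x^+\cup u-\partial(y^+\cup u)$. It follows that $z$ is locally cohomologous to $\ell\cup a_v$, where
$$a_v=u\cup x-x^+\cup u-\gamma$$
is a $1$-cocycle with values in $\Q_p(1)$. We estimate the local invariants.

\emph{Places above $p$.} The image of $u$ in $\bV_v^-/\bT_v^-$ is Galois invariant. These invariants are killed by $p$, since the reduction of $A$ has fewer than $p^2$ points over $\F_p$. So we may choose $u\in p^{-1}\bT$. Then $a_v$ has values in $p^{-2}\Z_p(1)$, and $\inv_v(z)\in p^{-2}\Z_p$.

\emph{Places prime to $p$.} Let $\tau:I_v\to\Z_p(1)$ be the tame character, and write $a_v|_{I_v}=r_v\tau$ with $r_v\in\Q_p$. Since $\ell$ is unramified at $v$, we have $\inv_v(z)=\pm\ell(\Fr_v)r_v$. Here and below the signs are independent of $v$. Suppose that $p^n$ kills $\rH^1(I_v,\bT)_{\mathrm{tors}}$. Then $u\in p^{-n}\bT+\bV^{I_v}$. The space $\bV^{I_v}$ is orthogonal to $x(\sigma)=(\sigma-1)u$ for $\sigma\in I_v$, so $r_v\in p^{-n}\Z_p$. There are three cases.
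\begin{itemize}
\item If $v\notin\Sigma\cup\cQ\cup\cR$, then $\bT$ is unramified and we may take $n=0$.
\item If $v\in\cQ\cup\cR$, then inertia acts through powers of $\zeta$ and we may take $n=1$.
\item If $v\in\Sigma$, pass to a subgroup of $I_v$ of index prime to $p$ which acts trivially on $\cO$ and unipotently on $T_pA$. This is possible because $p\geq5$. We see that we may take $n=0$ if $\ord_vj(E)\geq0$, and $n=v_p(\ord_vj(E))$ otherwise. In the latter case $\inv_v(z)\in p^{-\omega(v)}\Z_p$.
\end{itemize}
Since $\omega_0\geq3$, we conclude that $p^{\omega_0}\inv_v(z)\in p\Z_p$ for every $v\notin\cT$.

\emph{Places in $\cT$.} Here the local Galois action on $\cO$ is trivial, and $T_pA=\Z_p(1)\oplus\Z_pe$ with $\sigma e=e+n_v\tau(\sigma)$ for $\sigma\in I_v$, where $n_v=\ord_vq_v$. Write $u\equiv e\otimes\beta/n_v$ modulo $\Q_p(1)\otimes\cO$. Then $x(\sigma)=\tau(\sigma)\otimes\beta$ on $I_v$. Thus $\beta\in\cO$, and Kummer theory shows that $\beta$ reduces to $b_v(c_A)$ modulo $\pi$. Pairing $u$ with $x(\sigma)$ gives
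$$r_v\equiv\pm(\beta,\beta)/n_v\pmod{\Z_p}.$$

Multiply \eqref{eqn:reciprocity} by $p^{\omega_0}$ and reduce modulo $p$. By \eqref{eqn:trace} and \eqref{eqn:Q}, we obtain $Q(c_A)=0$. This contradicts the definition of an isolated class.
\end{proof}

\subsection{The construction of the point}
\begin{prop}\label{prop:point}
The extension $F'/F$ satisfies the two equalities in Theorem \ref{thm:affine}, and the restriction of $c_E$ to $F'$ is the Kummer class of a point of $E(F')$.
\end{prop}
\begin{proof}
By (F4) and Theorem \ref{thm:known}(2), we have $\Sel(F,V_pA^\eta)=0$ for both $A$. By \eqref{eqn:induction}, the representation induced from $V_pA^\eta|_{G_{F'}}$ is $V_pA^\eta\oplus\bV$. Shapiro's lemma and Proposition \ref{prop:rigid} show that $V_pE^\eta$ and $V_pE^{\eta\kappa}$ are rigid of rank one over $F'$.

We check the other hypotheses of Proposition \ref{prop:converse} for $E^\eta/F'$ and $K=F'(\kappa)$. The degree $[F':\Q]$ is even. The curve $E^\eta/F'$ is modular, $p$ is suitable for it, and it has split multiplicative reduction above $\cT$. The extension $K/F'$ ramifies at some finite place, by (F3) and because $[F':F]$ is odd. Finally, a finite place of $F'$ which divides $2p\mathfrak d_{F'}$ or is bad for $E^\eta$ lies above a place listed in (F3) or above $\cQ\cup\cR$. The character $\kappa$ is trivial at all of these.

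So $E^\eta/F'$ has algebraic and analytic rank one. Since $E^\eta/F$ has algebraic and analytic rank zero, the equalities in Theorem \ref{thm:affine} follow from \eqref{eqn:induction}.

Now take $A=E$. We have shown that $B(F)$ has rank one. The module $\Sel(F,\bT)$ is free of rank one, and its quotient by $B(F)\otimes\Z_p$ is torsion-free, so this quotient is zero. By Lemma \ref{lem:rankone}, there is a point $P\in B(F)$ whose Kummer class reduces to $c_E$.

Let $\iota:E\to\mathrm{Res}_{F'/F}E$ be the diagonal map, and let $\mathrm{Tr}$ be the trace in the other direction. The endomorphism $\iota\circ\mathrm{Tr}-p$ of $\mathrm{Res}_{F'/F}E$ kills $\iota(E)$, so it defines a homomorphism $\varphi:B\to\mathrm{Res}_{F'/F}E$. On $B[p]$, the map $\varphi$ is the reduction $B[p]\to\bT/\pi=E[p]$ followed by $\iota$. Hence the Kummer class of $\varphi(P)\in E(F')$ is the restriction of $c_E$.
\end{proof}

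\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:affine}}\label{subsec:proofs}
\subsubsection{Theorem \ref{thm:affine}}
Take for $S$ the set of places above $p\infty$, and apply Propositions \ref{prop:base}, \ref{prop:isolate} and \ref{prop:point}. There are infinitely many sets $\cQ$, and $L/F$ ramifies at every prime of $\cQ$. So infinitely many fields $F'$ occur. \qed

\subsubsection{Theorem \ref{thm:main}}
By induction on the period, it is enough to prove the following statement. Let $F/k$ be $S$-solvable, let $p$ be a prime dividing $n$, and let $\xi\in\rH^1(F,E)[p]$ be locally trivial at $S$. Then $\xi$ vanishes over an $S$-solvable extension of $F$.

The class $\xi$ is locally non-trivial at only finitely many places, and none of them lies in $S$. By Lemma \ref{lem:CHT}, we may assume that $\xi\in\Sha(E/F)[p]$.

Suppose that $p\geq5$. Then the working hypotheses hold. Enlarge $F$ as in Proposition \ref{prop:base}, and lift $\xi$ to $c\in\Sel(F,E[p])$. By Proposition \ref{prop:isolate}, $c$ is a linear combination of two isolated classes. By Proposition \ref{prop:point}, each of them becomes a Kummer class over an $S$-solvable extension. So $\xi$ vanishes over the compositum of these two extensions.

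For $p\in\{2,3\}$ the argument is classical. By Cassels \cite{Cas}, the curve $C_\xi$ representing $\xi$ has an $F$-rational divisor of degree $p$. Its complete linear system is $\mathbb P_F^{p-1}$. For $v\in S$, the member through $p-1$ general points of the infinite set $C_\xi(F_v)$ consists of $p$ distinct $F_v$-rational points. This is an open condition on $\mathbb P^{p-1}(F_v)$. By weak approximation, some $F$-rational member satisfies it for all $v\in S$. The splitting field of that member is split at $S$, has Galois group contained in $S_3$, and splits $\xi$.

It remains to prove the assertion on degrees. Let $M/k$ be an $S$-solvable Galois extension with $C(M)\neq\emptyset$. By Hall's theorem, $\Gal(M/k)$ has a subgroup $H$ of order prime to $n$ whose index involves only primes dividing $n$. The class of $C$ over $M^H$ is killed by both $n$ and $|H|$, so it is zero. \qed

\subsubsection{A remaining question}
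The construction in \S\ref{sec:selmer} makes no use of ordinary reduction. That hypothesis is needed only to pass from a Selmer class to a point.

\begin{ques}
Does every genus one curve over $\Q$ with a real point have a point over a totally real solvable number field?
\end{ques}

\end{document}
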